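\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools}
\usepackage[a4paper,margin=23mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{externalinput}[theorem]{External input}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\HH}{\mathsf H}
\newcommand{\LL}{\mathcal L}
\newcommand{\E}{\mathcal E}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[The cone square function with loss $\sqrt{\log R}$]{The square function estimate for cones with a square-root logarithmic loss}
\author{Claude}
\date{Autonomous unpublished manuscript}
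\begin{document}
\begin{abstract}
We prove the reverse square function estimate for the light cone in $\R^{n+1}$ at $p=2n/(n-1)$ with loss $(\log R)^{1/2}$. For $n\ge3$ the previous exponent was $5(n-1)/(2n)$, and no exponent below $\frac12-\frac1{2n}$ is possible. The proof does not assume local smoothing, and it lowers the logarithm in that estimate as well. For elliptic quadrics in $\R^n$ we obtain the exponent $\frac12-\frac1{2n}$. We also show that for $n\ge3$ a power of $\log R$ is unavoidable at every $2<p\le 2n/(n-1)$, for both the cone and the paraboloid.
\end{abstract}
\maketitle

\section{Introduction}
Let $n\ge2$ and $R\ge2$, and put
\[
 p_n=\frac{2n}{n-1},\qquad L=\log(2R).
\]
Fix $C_0\ge2$. A maximal $R^{-1/2}$-separated set $\{\omega_\theta\}\subset S^{n-1}$ determines the canonical sectors
\[
 \theta=\bigl\{(\xi,\tau):1\le|\xi|\le2,\ \ \bigl|\xi/|\xi|-\omega_\theta\bigr|\le C_0R^{-1/2},\ \ \bigl|\tau-|\xi|\bigr|\le C_0R^{-1}\bigr\}
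\]
of the light cone in $\R^{n+1}$. Let $C_p(R)$ be the least constant such that
\begin{equation}\label{eq:sf}
 \Bigl\|\sum_\theta f_\theta\Bigr\|_p\le C_p(R)\Bigl\|\Bigl(\sum_\theta|f_\theta|^2\Bigr)^{1/2}\Bigr\|_p
\end{equation}
for every such net and all Schwartz functions with $\supp\widehat f_\theta\subset\theta$.

\begin{theorem}[Cone]\label{thm:main}
For $2\le p\le p_n$ we have $C_p(R)\lesssim_{n,C_0}L^{n(1/2-1/p)}$. In particular,
\[
 C_{p_n}(R)\lesssim_{n,C_0}[\log(2R)]^{1/2}.
\]
\end{theorem}

Temur \cite{T} obtained the exponent $5/p_n$ at $p=p_n$ and the exponent $n(1-2/p)(5/p_n+1)$ for $p<p_n$, assuming several statements from the OpenAI manuscript \cite{OAI}. Theorem~\ref{thm:main} lowers the exponent for every $p>2$ and assumes none of those statements.

Let $\Sigma\subset\R^n$ be a sphere or ellipsoid, or a compact patch of an elliptic paraboloid or of a two-sheet hyperboloid. Define $C_p^\Sigma(R)$ by \eqref{eq:sf}, where $\theta$ now runs over the $C_0R^{-1}$-neighborhoods of caps of radius $C_0R^{-1/2}$ centered on a maximal $R^{-1/2}$-separated subset of $\Sigma$. In \cite{T} these constants inherit the bounds for the cone. We can do better than that.

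\begin{theorem}[Elliptic quadrics]\label{thm:quadric}
For $2\le p\le p_n$ we have $C_p^\Sigma(R)\lesssim_{\Sigma,C_0}L^{(n-1)(1/2-1/p)}$. In particular, $C^\Sigma_{p_n}(R)\lesssim L^{1/p_n}$.
\end{theorem}

For the parabola at $p=4$ there is no loss at all \cite{F2}. One might expect the same in higher dimensions, at least below the critical exponent. This is false.

\begin{theorem}[A logarithm is necessary]\label{thm:lower}
Let $n\ge3$, let $\Sigma$ be a patch of the paraboloid, and let $R$ be large. For $2<p<p_n$,
\[
 \min\{C_p(R),C_p^\Sigma(R)\}\gtrsim L^{\gamma/p},\qquad
 \gamma=\frac{(n-2)(p-2)^2}{8-2(2n-3)(p-2)}>0.
\]
At the endpoint, $C_{p_n}^\Sigma(R)\gtrsim L^{\frac12-\frac1n}(\log L)^{-1/p_n}$.
\end{theorem}

It is shown in \cite{T} that $C_{p_n}(R)\gtrsim L^{1/p_n}$, and the natural conjecture is that this is the true order. We do not prove that conjecture. Our results place the optimal endpoint exponent in $[\frac12-\frac1{2n},\frac12]$ for the cone and in $[\frac12-\frac1n,\frac12-\frac1{2n}]$ for the paraboloid. In each case a gap of $1/(2n)$ remains.

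The method also improves the critical local smoothing bound of \cite{OAI}, whose exponent is $2/p_n=1-1/n$, for every $n\ge3$.

\begin{theorem}[Critical local smoothing]\label{thm:ls}
For $\phi\in C_c^\infty(\R^n\setminus\{0\})$,
\[
 \|e^{it|D|}\phi(D/R)g\|_{L^{p_n}(\R^n\times[1,2])}\lesssim_{n,\phi}L^{1/2}\|g\|_{p_n}.
\]
\end{theorem}

\subsection{Earlier work and the origin of the method}
For $n=2$, the estimate \eqref{eq:sf} at $p=4$ with loss $R^\varepsilon$ is due to Guth, Wang and Zhang \cite{GWZ}. Cushman, Demeter and Wu \cite{CDW} found the sharp loss $L^{1/4}$, which is stronger than our endpoint bound in that dimension. Temur treated $n=3$ in \cite{T4} and all dimensions in \cite{T}.

Our method descends from \cite{OAI}, which we know through the accounts in \cite{T,W}. The Gaussian lift, its conserved current, the quaternionic Hessian and the rank-one background $\lambda|\Phi|^2$ all come from that manuscript. We derive again the properties we need. From \cite{T} we take the idea of separating the caps at large auxiliary radius, the temporal reproducing formula, interpolation on unrestricted vector spaces, and slicing. Testing a conserved positive tensor against a Monge--Amp\`ere potential is the argument behind Serre's compensated integrability \cite{S}; its relation to \cite{OAI} is explained in \cite{W}. Our trace estimates adapt an inequality of B\l ocki \cite{B}. The example for Theorem~\ref{thm:lower} uses a Besicovitch set in the spirit of Fefferman \cite{F1}, a variant of Keich's construction \cite{K}, and C\'ordoba's $L^2$ argument \cite{C}.

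\subsection{The proof}
In \cite{OAI,T} a Monge--Amp\`ere equation is solved on every fiber, and the norm of the wave is recovered from the value of an energy. We instead solve one equation in all the variables, with source where the wave is large. We recover the norm by pairing the current with the Hessian of the solution $V$.

This needs a current of high rank. A single current has rank one, but the sum of the currents from $n$ Lorentz frames has rank at least $n-1$ out of $n$. Supplying the last direction costs $L^{1/n}$. For quadrics, translations supply it at no cost.

Conservation then bounds the pairing by an integral at auxiliary radius $R$, where the caps separate, and in turn by a trace of $V$ at the initial time. The trace costs $L^{(n-1)/n}$. The total loss is therefore $L$ in the square of the norm for the cone, and $L^{(n-1)/n}$ for quadrics.

\section{Reduction to data at one time}\label{sec:reduction}
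Put $m=n-1$, $N=n+1$ and $q=p_n/2=n/m$, so that $q$ is dual to $n$. We write $\la x\ra=(1+|x|^2)^{1/2}$, and dot products are complex bilinear. We may assume that $R$ is large.

Use null coordinates $x=(T,X,y)\in\R\times\R^m\times\R$ and parametrize the cone by
\[
 \xi(\kappa,v)=\kappa\bigl(\tfrac12|v|^2,-v,1\bigr),\qquad \xi'=(-\kappa v,\kappa).
\]
Let $\mathcal D=\{|\kappa-1|+|v|\le\eta\}$, where $\eta>0$ is a small dimensional constant. Take points $v_\theta$, with $O(1)$ of them in any ball of radius $R^{-1/2}$. Take symbols $a_\theta$ supported in $\mathcal D\cap\{|v-v_\theta|\lesssim R^{-1/2}\}$, with $|\partial_\kappa^j\partial_v^ka_\theta|\lesssim R^{|k|/2}$. For $g$ defined on the slice $T=0$, set
\[
 U_\theta g(x)=(2\pi)^{-n}\int e^{ix\cdot\xi}a_\theta(\kappa,v)\widehat g(\xi')\,d\xi'.
\]
Substituting $v=v_\theta+R^{-1/2}\nu$ gives
\begin{equation}\label{eq:kernel}
 U_\theta g(x)=R^{-m/2}\int K(\mathsf X,\mathsf y)g(X',y')\,dX'dy',
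\end{equation}
where
\[
 \mathsf X=R^{-1/2}(X-X'-Tv_\theta),\qquad \mathsf y=y-y'-v_\theta\cdot(X-X')+\tfrac12T|v_\theta|^2.
\]
For $|T|\lesssim R$, the function $K=K_{\theta,T}$ stays in a bounded subset of the Schwartz class.

\begin{proposition}[Estimate from one time]\label{prop:fixed}
Let $2\le p\le p_n$, let $g_\theta\in L^p(\R^n)$ be arbitrary, and put $S=(\sum_\theta|g_\theta|^2)^{1/2}$. Then
\[
 \Bigl\|\sum_\theta U_\theta g_\theta\Bigr\|_{L^p(R\le|T|\le2R)}\lesssim L^{n(1/2-1/p)}R^{1/p}\|S\|_p.
\]
\end{proposition}

The case $p=2$ is Plancherel's theorem. Since the $g_\theta$ are unrestricted, interpolation reduces the proposition to $p=p_n$, which is proved in Section~\ref{sec:endpoint}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The multipliers of a fixed finite partition of unity are bounded on $L^p(\ell^2)$. After applying one of them, a rotation and a dilation, the spectrum of $f_\theta$ consists of points $\xi(\kappa,v)+(s,0,0)$ with
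\[
 |\kappa-1|+|v|\le\eta/2,\qquad |v-v_\theta|\le CR^{-1/2},\qquad |s|\le C/R.
\]
Choose $a_\theta=1$ on this set of $(\kappa,v)$.

We need a reproducing kernel that vanishes near zero. Take a Schwartz function $\varphi_0$ with $\widehat\varphi_0=1$ on $[-C,C]$, and an interval $I=[-c,c]$ with $2c\|\varphi_0\|_\infty\le\frac12$. Put $\varphi_{j+1}=\varphi_0*(\1_I\varphi_j)$, so that $\|\1_I\varphi_j\|_1\lesssim2^{-j}$. Then $\varphi=\1_{\R\setminus I}\sum_j\varphi_j$ is bounded and rapidly decreasing. On $[-C,C]$ we have $\widehat\varphi=\sum_j(\widehat\varphi_j-\widehat\varphi_{j+1})=1$. Therefore
\[
 f_\theta(T,\cdot)=\int\varphi(s/R)\,U_\theta[f_\theta(T-s,\cdot)](s,\cdot)\,\frac{ds}R.
\]
H\"older's inequality and a change of variables give
\[
 \Bigl\|\sum_\theta f_\theta\Bigr\|_p^p\lesssim\iint|\varphi(s/R)|\,\Bigl\|\sum_\theta U_\theta[f_\theta(T,\cdot)](s,\cdot)\Bigr\|_p^p\,\frac{ds}R\,dT.
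\]
On the range $R'\le|s|\le2R'$, where $R'=2^jcR$ and $j\ge0$, split each $a_\theta$ into $O(2^{jm/2})$ symbols at scale $R'$. Apply Proposition~\ref{prop:fixed} at that scale, giving each piece the datum $f_\theta(T,\cdot)$. This costs $2^{O(j)}$, which the decay of $\varphi$ absorbs. Integration in $T$ finishes the proof.
\end{proof}

\section{Preliminaries}\label{sec:prelim}
Identify $\mathbb H^N$ with $\C^N_z\times\C^N_\zeta$, and write $z=x+ix'$. The quaternionic Hessian of a real function $u$ is the Hermitian form
\begin{equation}\label{eq:H}
 \HH u(\alpha,\beta)=\bigl(|\alpha\cdot\partial_z+\beta\cdot\partial_\zeta|^2+|\bar\alpha\cdot\partial_\zeta-\bar\beta\cdot\partial_z|^2\bigr)u,
\end{equation}
where $|Y|^2=Y\overline Y$. It is invariant under $\mathsf J(\alpha,\beta)=(-\bar\beta,\bar\alpha)$, as are all forms below. The eigenvalues of such a form come in equal pairs, and we count each pair once. Their product is the Moore determinant $\det$, a polynomial of degree $N$. Its polarization $\det(H_1,\dots,H_N)$ is nonnegative on nonnegative forms \cite[Section~1]{A}. A superscript $[j]$ denotes an argument repeated $j$ times.

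Put $A:H=\frac12\operatorname{tr}_\C(AH)$. For $A,H\ge0$,
\begin{equation}\label{eq:amgm}
 A:H\ge N(\det A\det H)^{1/N}.
\end{equation}
For a vector $\chi$ let $[\chi]=\chi\chi^*+\mathsf J\chi(\mathsf J\chi)^*$, so that $[\chi]:H=H(\chi)$.

The following facts are immediate from \eqref{eq:H}. We have $\HH|\zeta|^2=I$, $\HH|x|^2=\frac12I$ and $I:\HH u=\frac14\Delta u$. If $\Gamma$ is convex, then $\HH\Gamma(u)\ge\Gamma'(u)\HH u$. The condition $\HH u\ge0$ is preserved by real linear maps acting simultaneously on $z$ and $\zeta$. Finally, let $\ell$ be a real linear form and let $G$ be a function of $t=(\ell(x),\ell(\zeta))\in\R\times\C=\R^3$. Then
\begin{equation}\label{eq:HG}
 \HH G(\alpha,\beta)=\tfrac14(|\ell(\alpha)|^2+|\ell(\beta)|^2)\Delta_tG.
\end{equation}

We import two published theorems.

\begin{externalinput}[Alesker {\cite[Proposition 2.1.6]{A}}]\label{in:alesker}
For smooth $u_2,\dots,u_N$, the operator $u\mapsto\det(\HH u,\HH u_2,\dots,\HH u_N)$ is formally self-adjoint. It therefore has the form $\operatorname{div}(a\nabla u)$ with $a$ real and symmetric.
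\end{externalinput}

\begin{externalinput}[Zhu {\cite[Theorem 1.1]{Z}}; see also \cite{MZ}]\label{in:zhu}
Let $\Omega\subset\mathbb H^N$ be a smooth bounded domain. Suppose that $F,\underline U\in C^\infty(\overline\Omega)$ satisfy $\HH\underline U>0$ and $\det\HH\underline U\ge F>0$. Then there is $U\in C^\infty(\overline\Omega)$ with $\HH U>0$, $\det\HH U=F$, and $U=\underline U$ on $\partial\Omega$.
\end{externalinput}

\begin{lemma}[Integration by parts]\label{lem:parts}
Let $\mathcal T=\operatorname{div}(a\nabla\,\cdot\,)$ with $a\ge0$. If $u,\psi\in C^\infty(\overline\Omega)$ are nonpositive and $u=0$ on $\partial\Omega$, then for integers $j\ge1$
\[
 \int_\Omega|u|^j\,\mathcal T\psi\le j\int_\Omega|\psi|\,|u|^{j-1}\,\mathcal Tu.
\]
\end{lemma}
\begin{proof}
Apply Green's formula and use $\mathcal T|u|^j\ge-j|u|^{j-1}\mathcal Tu$. The boundary term vanishes if $j\ge2$. If $j=1$ it is $\int_{\partial\Omega}\psi|\nabla u|\,a(\nu,\nu)\le0$, where $\nu$ is the unit normal.
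\end{proof}

\section{The Monge--Amp\`ere potential}\label{sec:potential}
Write $\zeta=(\tau,P,Z)\in\C\times\C^m\times\C$, and put
\[
 \Phi=2\tau Z-P\cdot P,\qquad \mathcal N=\{\zeta\ne0:\Phi(\zeta)=0\},\qquad d\sigma=\delta(\Phi)\,d\zeta=|2\tau|^{-2}d\tau\,dP.
\]
The form $B=\HH|\Phi|^2$ equals $|\beta\cdot\nabla\Phi|^2+|\bar\alpha\cdot\nabla\Phi|^2$. It has rank one, with eigenvalue $|\nabla\Phi|^2$. We call its kernel \emph{horizontal}, write $\Pi$ for the orthogonal projection onto it, and write $\det'$ for the determinant on it. Then
\begin{equation}\label{eq:horiz}
 \det(B,H_1,\dots,H_n)=N^{-1}|\nabla\Phi|^2\,{\det}'(H_1,\dots,H_n).
\end{equation}
A \emph{horizontal field} is a smooth field $A$ of forms, independent of $x'$, with range in $\ker B$. The operator $A:\HH$ then commutes with multiplication by functions of $\Phi$. It therefore acts on functions on $\R^N\times\mathcal N$, regarded as independent of $x'$. For compactly supported $A$ and bounded $V$, we define
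\[
 \la A,V\ra=\int A:\HH V\,dx\,d\sigma
\]
in the sense of distributions. Put $R_1=R^{11}$ and $\mathcal M=\R^N\times(\mathcal N\cap\{|\zeta|<R_1\})$.

\begin{proposition}\label{prop:potential}
Let $0\le W\in C_c^\infty(\R^N\times\{\frac12<|\zeta|<2\})$. There is a function $V$ on $\mathcal M$, with $-8R_1^2\|W\|_\infty\le V\le0$, that has the following properties. All integrals are over $\mathcal M$ with respect to $dx\,d\sigma$.
\begin{enumerate}
\item[(a)] If $A\ge0$ is horizontal and $0\le\varphi\in C_c^\infty(\mathcal M)$, then $\la\varphi A,V\ra\ge\int\varphi\,({\det}'A)^{1/n}W$.
\item[(b)] For a fixed real linear form $\ell$ and a fixed $C$, with $t=(\ell(x),\ell(\zeta))$,
\[
 \int_{|t|\le C,\ |\ell(\zeta)|\ge1}|V|^n\la\zeta\ra^{-4m}\lesssim L^m\int\la\ell(x)\ra^{-1}W^n.
\]
\item[(c)] Let $\varphi_j$ be disjointly supported translates in $x$ of a fixed nonnegative test function supported in $\{\frac12<|\zeta|<2\}$. Then $\sum_j\la\varphi_j\Pi,V\ra^n\lesssim L^m\int W^n$.
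\end{enumerate}
\end{proposition}
\begin{proof}
\textbf{The Dirichlet problem.} We may assume $W\ne0$. For a large integer $k$, put $\lambda=k^{2N}$ and
\[
 r=\frac{|\zeta|^2}{4R_1^2}+\frac{|z|^2}{k^2}+k^2|\Phi|^2-1,\qquad \Omega=\{r<0\},\qquad F=|\nabla\Phi|^2W^n+\lambda^{-2}.
\]
The radial derivative of $r$ is positive away from the origin, so $\Omega$ is a smooth bounded domain. The function $\underline U=\lambda|\Phi|^2+8R_1^2\|W\|_\infty r$ satisfies $\HH\underline U\ge\lambda B+2\|W\|_\infty I$. Hence $\det\HH\underline U>\lambda F$ for large $k$. External input~\ref{in:zhu} gives $U=\lambda|\Phi|^2+u$ with
\[
 \HH U>0,\qquad \det\HH U=\lambda F,\qquad u|_{\partial\Omega}=0.
\]
At an interior maximum of $u$ we would have $\HH U\le\lambda B$. At an interior minimum of $U-\underline U$ we would have $\HH U\ge\HH\underline U$. Both are impossible, so $-8R_1^2\|W\|_\infty\le u\le0$. Note also that $\HH u=\HH U>0$ on horizontal vectors.

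\textbf{The limit.} Let $\vartheta\ge0$ be a test function of integral one, supported in the ball of radius $\frac12$ in $\R^N\times\C$. Put
\[
 dm_k=k^{2-N}\vartheta(x'/k,k\Phi)\,dx\,dx'\,d\zeta.
\]
Tested against continuous functions of $(x,\zeta)$ with compact support in $\{0<|\zeta|<R_1\}$, these measures converge to $dx\,d\sigma$. Since $u=u_k$ is uniformly bounded, along a subsequence $u\,dm_k$ converges to $V\,dx\,d\sigma$, with $V$ in the stated range. Weighted $L^n$ norms are lower semicontinuous in this limit.

Let $A$ be a compactly supported horizontal field, extended off $\mathcal N$ as a horizontal field. When we integrate $\int A:\HH u\,dm_k$ by parts, no derivative of $\vartheta$ in the $\Phi$ variable appears, and each derivative in $x'$ gains $1/k$. Thus
\begin{equation}\label{eq:limit}
 \int A:\HH u\,dm_k\longrightarrow\la A,V\ra.
\end{equation}

\textbf{Proof of (a).} By continuity we may assume that $A$ is positive definite on $\ker B$. Put $\varrho=\varphi\,({\det}'A)^{1/n}W$ and $A^\perp=\lambda^{-1}|\nabla\Phi|^{-2}\varrho\,(I-\Pi)$. Then $\det(\varphi A+A^\perp)\det\HH U\ge\varrho^N$. By \eqref{eq:amgm},
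\[
 N\varrho\le(\varphi A+A^\perp):\HH U=\varphi A:\HH u+\varrho+A^\perp:\HH u.
\]
Integrate against $m_k$. The last term contributes $O(k^2/\lambda)$ after integration by parts, so \eqref{eq:limit} gives (a).

\textbf{Proof of (b).} Let $G\le0$ be smooth with $\HH G\ge0$. Multilinearity gives
\[
 \lambda F=\det(\HH u,\HH U^{[n]})+\lambda\det(B,\HH u^{[n]}).
\]
By External input~\ref{in:alesker} and Lemma~\ref{lem:parts},
\[
 \int_\Omega|G|\det(\HH u,\HH U^{[n]})\ge\int_\Omega|u|\det(\HH G,\HH U^{[n]})\ge0.
\]
It follows that $\int_\Omega|G|\det(B,\HH u^{[n]})\le\int_\Omega|G|F$.

Put $\psi=\log(1+|\zeta|^2)-\log(1+4R_1^2)$. On $\Omega$ we have $-CL\le\psi\le0$ and $\HH\psi\ge\la\zeta\ra^{-4}I$. By \eqref{eq:horiz}, the mixed determinants that contain $B$ and otherwise only $\HH u,\HH\psi,\HH G$ are nonnegative, and the associated operators have $a\ge0$. Repeated use of Lemma~\ref{lem:parts}, which trades one factor $\HH\psi$ or $\HH G$ for $\HH u$ at each step, gives
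\begin{align}
 \int_\Omega|u|^n\det(B,\HH G,\HH\psi^{[m]})&\lesssim L^m\int_\Omega|G|F,\label{eq:tr1}\\
 \int_\Omega|u|^m\det(B,\HH u,\HH\psi^{[m]})&\lesssim L^m\int_\Omega F.\label{eq:tr2}
\end{align}
Take $G=-\la t\ra^{-1}$, so that $\Delta_tG=3\la t\ra^{-5}$. By \eqref{eq:HG}, for $|t|\le C$ the determinant in \eqref{eq:tr1} is at least $c\la\zeta\ra^{-4m}|\nabla\Phi\wedge\ell|^2$. Contraction with the radial vector shows that $|\nabla\Phi\wedge\ell|\gtrsim|\ell(\zeta)|$ on $\mathcal N$. Also $|x'|\le k$ and $|\Phi|\le1/k$ on $\Omega$, so
\[
 \limsup_k\,k^{2-N}\int_\Omega|G|F\lesssim\int|G|W^n\,dx\,d\sigma.
\]
Multiplying \eqref{eq:tr1} by $k^{2-N}$ and passing to the limit proves (b).

\textbf{Proof of (c).} Put
\[
 h_j=\int\varphi_j\,\Pi:\HH u\,dm_k,\qquad I_j=\int\varphi_j|u|^m\,\Pi:\HH u\,dm_k.
\]
Given $h>0$, choose a smooth convex nondecreasing $\Gamma\ge-2h$ with $\Gamma(s)=s$ on $[-h,0]$. The part of $h_j$ where $|u|\le h$ is at most $\int\varphi_j\Pi:\HH\Gamma(u)\,dm_k$. This is at most $Ch$, by the integration by parts used for \eqref{eq:limit}. The remaining part is at most $h^{-m}I_j$. The choice $h=h_j/(2C)$ gives $h_j^n\lesssim I_j$. On the support of $\varphi_j$ the determinant in \eqref{eq:tr2} is at least $c\,\Pi:\HH u$. Summing in $j$ and passing to the limit proves (c).
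\end{proof}

\begin{remark}[The unconstrained case]\label{rem:flat}
The same proof, with $\Phi$, $B$ and $\lambda$ deleted, works on $\R^n\times\{\zeta\in\C^n:|\zeta|<R_1\}$ with Lebesgue measure. One solves $\det\HH u=W^n+k^{-4n}$ in $\mathbb H^n$. All directions are horizontal, and $W$ may be supported near $\zeta=0$. Property (a) comes directly from \eqref{eq:amgm}, and (b) holds without the restriction $|\ell(\zeta)|\ge1$.
\end{remark}

\section{Currents in several Lorentz frames}\label{sec:current}
For $w=(w_0,w')$ and $\tilde w$ in $\C\times\C^m$, define the symmetric bilinear map
\[
 Q(w,\tilde w)=\bigl(w_0\tilde w_0,\ \tfrac12(w_0\tilde w'+\tilde w_0w'),\ \tfrac12w'\cdot\tilde w'\bigr).
\]
It satisfies
\begin{equation}\label{eq:square}
 \xi(\kappa,v)\cdot Q(w,\tilde w)=\tfrac\kappa2(w'-w_0v)\cdot(\tilde w'-\tilde w_0v).
\end{equation}
For $b\in\{0,e_1,\dots,e_m\}\subset\R^m$, let
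\[
 \Lambda_b(T,X,y)=(T+b\cdot X+\tfrac12|b|^2y,\ X+by,\ y),\qquad Q_b=\Lambda_bQ.
\]
These maps preserve $\Phi$ and $\sigma$. Define $(\kappa_b,v_b)$ by $\Lambda_b^{\mathsf T}\xi(\kappa,v)=\xi(\kappa_b,v_b)$. It depends smoothly on $(\kappa,v)\in\mathcal D$ and equals $(1,0)$ at $(1,0)$. The map $\zeta=Q_b(w,w)$ is a double cover of a dense open subset of $\mathcal N$ by $\{w_0\ne0\}$, which we call the chart $b$. In it, $d\sigma=|w_0|^{2m-2}dw$.

The \emph{lift} of a wave $f(x)=\int e^{ix\cdot\xi}a(\kappa,v)\,d\kappa\,dv$ is the $\C^n$-valued function
\begin{equation}\label{eq:lift}
 \Psi^b(x,w)=\int e^{ix\cdot\xi}e^{-\kappa_b|w'-w_0v_b|^2/2}\,(1,v_b)\,a(\kappa,v)\,d\kappa\,dv.
\end{equation}
The vector $\chi^b=(2iQ_b(\bar w,\Psi^b),\,2Q_b(w,\Psi^b))$ is horizontal at $\zeta=Q_b(w,w)$. Let $A^b$ be the horizontal field on the chart for which $A^b\,d\sigma$ is the image of $[\chi^b]\,dw$. This is the current. With $e_0,\dots,e_m$ the standard basis of $\C^n$ and $\Psi=\Psi^b$, put
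\begin{gather*}
 D_j=\partial_{w_j}+iQ_b(\bar w,e_j)\cdot\partial_x,\qquad E_j=\bar\partial_{w_j}+iQ_b(w,e_j)\cdot\partial_x,\\
 \LL^b=\sum_{j,k=0}^m\Psi_j\overline\Psi_k\,(D_j\overline D_k+\overline E_kE_j).
\end{gather*}

\begin{lemma}[Conservation]\label{lem:current}
The operator $\LL^b$ is real and symmetric with respect to $dx\,dw$. On functions of $(x,Q_b(w,w))$ it equals $[\chi^b]:\HH$.

Let $V$ be as in Proposition~\ref{prop:potential}. Let $\phi\ge\phi_1\ge0$ be test functions of $(x,w)$, even in $w$ and supported where $|\zeta|<R_1$, with $\phi_1$ supported in $\{w_0\ne0\}$. Then
\begin{equation}\label{eq:test}
 0\le\la\phi_1A^b,V\ra\le\int V\,\LL^b\phi\,dx\,dw.
\end{equation}
\end{lemma}
\begin{proof}
On functions independent of $x'$, the two vector fields in \eqref{eq:H} attached to $\chi^b$ are $\sum\Psi_jD_j$ and $-i\sum\overline\Psi_k\overline E_k$. The first-order parts of $D_j\overline D_k$ and $\overline E_kE_j$ are $\mp iQ_b(e_j,e_k)\cdot\partial_x$, and they cancel. Hence $\LL^b$ is real and agrees with $[\chi^b]:\HH$.

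By \eqref{eq:square}, the Gaussian in \eqref{eq:lift} is $e^{-\xi\cdot Q_b(w,\bar w)}$, so $\overline D_j\Psi=\overline E_j\Psi=0$. Also $\xi\cdot Q_b(\,\cdot\,,(1,v_b))=0$, so $\sum D_j\Psi_j=\sum E_j\Psi_j=0$. Therefore
\begin{equation}\label{eq:div}
 \sum_jD_j(\Psi_j\overline\Psi_k)=0,\qquad \sum_k\overline E_k(\Psi_j\overline\Psi_k)=0.
\end{equation}
The fields $D_j,E_j$ are divergence free. For real test functions $\phi,\tilde\phi$ we obtain
\[
 \int\phi\,\LL^b\tilde\phi=-\int\sum_{j,k}\Psi_j\overline\Psi_k\bigl(D_j\phi\,\overline D_k\tilde\phi+\overline E_k\phi\,E_j\tilde\phi\bigr).
\]
The left side is real, and conjugating the right side exchanges $\phi$ and $\tilde\phi$. This proves symmetry.

Let $\rho_j=\rho(j^{-1}\log|w_0|)$, where $\rho$ increases smoothly from $0$ on $(-\infty,-2]$ to $1$ on $[-1,\infty)$. For large $j$, symmetry and property (a) give
\[
 0\le\la\phi_1A^b,V\ra\le\la\rho_j\phi A^b,V\ra=\int V\LL^b(\rho_j\phi).
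\]
Both $\nabla\rho_j$ and $\LL^b\rho_j=2|\Psi_0|^2\partial_{w_0}\bar\partial_{w_0}\rho_j$ tend to zero in $L^1_{\rm loc}$. Since $V$ is bounded, \eqref{eq:test} follows.
\end{proof}

\section{The endpoint estimate}\label{sec:endpoint}
We prove Proposition~\ref{prop:fixed} for $p=p_n$. Put $f=\sum U_\theta g_\theta$ and $\ell(x)=T$. Decompose the data into cubes of side $R$. By \eqref{eq:kernel}, for $|T|\le2R$ the wave from one cube is smaller than any power of $R$, with rapid decay, beyond distance $CR$ from that cube. We may therefore assume that all $g_\theta$ are supported in the cube at the origin and that $\|S\|_p=1$. We must show
\[
 \int_{R\le|\ell|\le2R}|f|^p\lesssim L^qR.
\]
For a suitable $R_0=CR$, the region $|x|>R_0$ contributes $O(1)$.

\subsection{Points where the wave is nearly plane}\label{sec:good}
Put $f^*(x)=\int_{\ell(Y)=0}|f(x-Y)|\,\eta^n\la\eta Y\ra^{-N}dY$. Suppose that $\mu(\kappa,v)$ ranges over a bounded set of smooth symbols. The spectrum of $f$ lies within $\eta$ of $(\kappa,v)=(1,0)$, so the usual kernel bound gives
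\begin{equation}\label{eq:plane}
 |\mu(D)f-\mu(1,0)f|\lesssim\eta f^*.
\end{equation}
On each slice $\{\ell=\mathrm{const}\}$ we have $\|f^*\|_p\lesssim\|f\|_p$, uniformly in $\eta$. Call $x$ \emph{good} if $f^*(x)\le C_1|f(x)|$. For a large dimensional constant $C_1$, the good points carry at least half of $\int|f|^p$ on each slice.

Fix a translate of $\Z^N$. Let $\mathcal X$ be the set of its good points with $|x|\le R_0$ and $R\le|\ell(x)|\le2R$, and put
\[
 \E=\sum_{x\in\mathcal X}|f(x)|^p.
\]
By averaging over the translates, it suffices to prove $\E\lesssim L^qR$. We may assume $\E\ge1$.

Choose $\zeta_*\in\mathcal N$ with $|\zeta_*|=1$ and $Z\ne0$ that lies in all the charts. Let $0\le\varphi\le1$ be a bump supported in a small neighborhood of $(0,\zeta_*)$ and equal to one at that point. Let $\varphi_x$ be its translate by $x$, and put
\[
 \phi_1=\sum_{x\in\mathcal X}\varphi_x,\qquad W=\sum_{x\in\mathcal X}|f(x)|^{2/m}\varphi_x.
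\]
Then $\int W^n\asymp\E$. Let $V$ be the potential of $W$ given by Proposition~\ref{prop:potential}. The quantities $\|f\|_\infty$, $\|V\|_\infty$ and $\sum\|g_\theta\|_2^2$ are all at most $R^C$.

\begin{lemma}[Lower bound]\label{lem:below}
We have $\sum_b\la\phi_1A^b,V\ra\gtrsim L^{-1/n}\E$.
\end{lemma}
\begin{proof}
First consider the plane wave $e^{iy}$. Its lift is $e^{iy}e^{-|w'|^2/2}e_0$ in every chart, so $A^b$ is a positive multiple of $[(0,\beta_b)]$, where $\beta_b=\Lambda_b(2w_0,w',0)$. The middle component of $\beta_b$ is $w'=(P-bZ)/w_0$. Since $Z\ne0$, these components span $\C^m$ as $b$ varies. Thus $\sum_bA^b$ has rank at least $m$ on the support of $\varphi$.

Now let $x\in\mathcal X$. By \eqref{eq:plane}, on the support of $\varphi_x$ the lifts of $f/f(x)$ differ by $O(\eta)$ from those of the translated plane wave. If $\eta$ is small, the field $A=\sum_bA^b$ of $f$ therefore has $m$ eigenvalues of size at least $c|f(x)|^2$ there. For $0<\epsilon<1$ it follows that
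\[
 {\det}'(A+\epsilon|f(x)|^2\Pi)\gtrsim\epsilon|f(x)|^{2n}.
\]
Apply (a), sum over $\mathcal X$, and use H\"older's inequality and (c):
\[
 c\,\epsilon^{1/n}\E\le\la\phi_1A,V\ra+\epsilon\sum_{x\in\mathcal X}|f(x)|^2\la\varphi_x\Pi,V\ra\le\la\phi_1A,V\ra+C\epsilon L^{m/n}\E.
\]
With $\epsilon=c'/L$ and $c'$ small, the last term is at most half of the left side.
\end{proof}

\subsection{The bound by the square function}
\begin{lemma}[Upper bound]\label{lem:above}
For each $b$ we have $\la\phi_1A^b,V\ra\lesssim R^{1/q}L^{m/n}\E^{1/n}$.
\end{lemma}

The two lemmas give $\E^{1/q}\lesssim LR^{1/q}$. This completes Proposition~\ref{prop:fixed} and Theorem~\ref{thm:main}.

\begin{proof}[Proof of Lemma~\ref{lem:above}]
Errors of size $O(1)$ are harmless because $\E\ge1$. Let $0\le\psi\le1$ be smooth, equal to one on $[0,1]$ and to zero on $[2,\infty)$.

\textbf{Passage to radius $R$.} Let $\Gamma$ be smooth, convex, zero on $(-\infty,0]$ and positive elsewhere. Put
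\begin{equation}\label{eq:cutoff}
 \phi_0=\Gamma\Bigl(1+\frac{|\zeta|^2-|x|^2}{4R_0^2}\Bigr)\psi\Bigl(\frac{|\zeta|}{R_0}\Bigr).
\end{equation}
Since $\HH(|\zeta|^2-|x|^2)=\frac12I$, we have $\HH\phi_0\ge0$ outside the set
\[
 \mathcal R=\{|x|\le3R_0,\ R_0\le|\zeta|\le2R_0\},
\]
and $\HH\phi_0=O(R^{-2})$ everywhere. Also $\phi_0\gtrsim\phi_1$. Apply \eqref{eq:test} to a multiple of $\phi_0\,\psi(|w|/R^5)$. Derivatives of the last factor occur only where $|w_0|^2\lesssim R$ and $|w'|\asymp R^5$, and there $\Psi^b$ is exponentially small. As $V\le0$,
\begin{equation}\label{eq:shell}
 \la\phi_1A^b,V\ra\lesssim1+R^{-2}\int_{\mathcal R}|V|\,|w|^2|\Psi^b|^2\,dx\,dw.
\end{equation}

Fix a small dimensional $c_0$, and take $\eta\ll c_0$. Where $|w'|>c_0|w_0|$, the Gaussian in \eqref{eq:lift} is at most $e^{-c|w|^2}$, and $|w|^2\gtrsim R$ on $\mathcal R$. This part contributes $O(1)$.

On the rest of $\mathcal R$, let $\hat w$ be the coordinate of the same point in the chart $0$. Then $|\hat w_0|^2\asymp|w|^2\asymp R$ and $dw\asymp d\hat w$. The map
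\[
 s\longmapsto\frac{s+\frac12(s\cdot s)b}{1+b\cdot s+\frac14|b|^2\,s\cdot s}
\]
is biholomorphic near zero. It sends $w'/w_0$ to $\hat w'/\hat w_0$ and $v_b$ to $v$. Hence $|w'-w_0v_b|\asymp|\hat w'-\hat w_0v|$. Put $d_\theta=|\hat w'-\hat w_0v_\theta|$. As in \eqref{eq:kernel},
\begin{equation}\label{eq:liftkernel}
 \Psi^b(x,w)=\sum_\theta R^{-m/2}\int K_\theta(\mathsf X,\mathsf y)\,g_\theta(X',y')\,dX'dy',
\end{equation}
where every Schwartz seminorm of $K_\theta$ decays rapidly in $d_\theta$.

\textbf{Comparison waves.} Let $M$ be a large fixed integer. For compactly supported $h\in L^2(\R^n)$, let $\Psi[h]$ be the lift in the chart $0$ of the wave
\[
 \int_{\kappa>0}e^{ix\cdot\xi}\kappa^Me^{-\kappa(1+|v|^2/2)}\,\widehat h(\xi')\,d\xi'.
\]
The integral now runs over all $v\in\R^m$. The lift is still smooth, and Lemma~\ref{lem:current} applies to it. The kernel of $h\mapsto\Psi_0[h](x,\hat w)$ is $\iint\kappa^{M+m}e^{-\kappa\mathsf q(v)}dv\,d\kappa$, where
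\[
 \mathsf q(v)=1+\tfrac12|v|^2+\tfrac12|\hat w'-\hat w_0v|^2-i\bigl(y-y'-v\cdot(X-X')+\tfrac12T|v|^2\bigr).
\]
This quadratic has Hessian $\mathfrak aI$, with $\mathfrak a=1+|\hat w_0|^2-iT$. Its critical value is
\begin{equation}\label{eq:Theta}
 \Theta=\mathsf q(v)-\frac{\nabla\mathsf q(v)\cdot\nabla\mathsf q(v)}{2\mathfrak a}\qquad\text{for any }v.
\end{equation}
Comparing the Gaussian integrals of $e^{-\kappa\mathsf q}$ and $|e^{-\kappa\mathsf q}|$ as $\kappa\to\infty$ shows that
\begin{equation}\label{eq:ReTheta}
 \operatorname{Re}\Theta\ge\min_{\R^m}\operatorname{Re}\mathsf q\gtrsim1+|\hat w'|^2/\la\hat w_0\ra^2.
\end{equation}
The kernel equals $c\,\mathfrak a^{-m/2}\Theta^{-M'}$, with $M'=M+m/2+1$. In particular it never vanishes.

In the region of \eqref{eq:liftkernel} we have $|\mathfrak a|\asymp R$. Taking $v=v_\theta$ in \eqref{eq:Theta} shows that $\Theta$ is a quadratic polynomial in $(\mathsf X,\mathsf y)$ with coefficients $O(\la d_\theta\ra^2)$. So the quotient of $R^{-m/2}K_\theta$ by this kernel is again a Schwartz function of $(\mathsf X,\mathsf y)$, with seminorms decaying rapidly in $d_\theta$. Write the quotient as the integral of its Fourier transform, and put
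\[
 h_{\theta,\nu}(X',y')=e^{-i\nu\cdot(R^{-1/2}X',\ y'-v_\theta\cdot X')}g_\theta(X',y'),\qquad \nu\in\R^n.
\]
Since $\sum_\theta\la d_\theta\ra^{-n}\lesssim1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:diag}
 |\Psi^b(x,w)|^2\lesssim\sum_\theta\int\la\nu\ra^{-N}|\Psi_0[h_{\theta,\nu}](x,\hat w)|^2\,d\nu.
\end{equation}
The functions $h_{\theta,\nu}$ do not depend on $(x,w)$, and $|h_{\theta,\nu}|=|g_\theta|$ pointwise.

\textbf{Return to the initial time.} Let $t=(T,\tau)$ and $t_0=(0,2)$. Let $\delta\ge0$ be a radial test function on the unit ball of $\R^3$, of integral one and positive near zero. Put $\delta_s(t)=s^{-3}\delta((t-t_0)/s)$ and, for a large constant $C$,
\begin{equation}\label{eq:green}
 G_R=\frac1{4\pi|t|}*(\delta_1-\delta_{CR}).
\end{equation}
By Newton's theorem, $G_R$ is nonnegative and compactly supported. By \eqref{eq:HG}, the operator of a comparison wave satisfies
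\[
 \LL^0G_R=2|\hat w_0|^2|\Psi_0[h]|^2(\delta_{CR}-\delta_1).
\]
Apply \eqref{eq:test} to $G_R(t)\,\psi(|\hat w|/R^5)\,\psi(|x|/s)$ and let $s\to\infty$. The limit is justified because $\Psi[h]$ is square integrable in $(X,y)$. Derivatives of the middle factor occur only where $|\hat w_0|^2\lesssim R$ and $|\hat w'|\asymp R^5$. There Plancherel's theorem and \eqref{eq:ReTheta} bound the $L^2(dX\,dy)$ norm of $\Psi[h]$ by $CR^{-M}\|h\|_2$. Consequently
\begin{equation}\label{eq:harnack}
 R^{-3}\int_{\mathcal R,\ |\hat w|\le R^5}|V||\hat w_0|^2|\Psi_0[h]|^2\,dx\,d\hat w\lesssim\int_{|t-t_0|\le1}|V||\Psi_0[h]|^2\,dx\,d\hat w+R^{-M}\|h\|_2^2.
\end{equation}
Here and below, integrals involving $V$ are restricted to $|\zeta|<R_1$.

When $|t-t_0|\le1$, we have $|\hat w_0|\asymp|\mathfrak a|\asymp1$ and $d\hat w\asymp d\sigma$. Taking $v=0$ in \eqref{eq:Theta} gives
\[
 \operatorname{Re}\Theta\ge c|X-X'|^2-C|\hat w'|^2,\qquad |\operatorname{Im}\Theta+y-y'|\lesssim|X-X'|^2+|\hat w'|^2.
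\]
Together with \eqref{eq:ReTheta}, this yields $|\Theta|\gtrsim\la\hat w\ra^2+|X-X'|^2+|y-y'|$. Hence
\[
 |\Psi_0[h]|^2\lesssim\la\hat w\ra^{-M}\bigl(|h|^2*\la\cdot\ra^{-N}\bigr)(X,y).
\]
Combining this with \eqref{eq:shell}, \eqref{eq:diag} and \eqref{eq:harnack}, we obtain
\[
 \la\phi_1A^b,V\ra\lesssim1+R\int_{|t-t_0|\le1}|V|\,\la\hat w\ra^{-M}\bigl(S^2*\la\cdot\ra^{-N}\bigr)\,dx\,d\hat w.
\]
Now $\|S^2\|_q=1$, and $|T|\gtrsim R$ on the support of $W$. By H\"older's inequality and (b), the last integral is at most $C(L^m\E/R)^{1/n}$. This proves the lemma.
\end{proof}

\subsection{Local smoothing}
\begin{proof}[Proof of Theorem~\ref{thm:ls}]
Rescale to unit frequency and localize to $\mathcal D$. The original time is a multiple of $\ell(x)=T+y$. We must show $\int_{R\le\ell\le2R}|f|^p\lesssim L^qR$, where $f$ is the wave generated by data $g$ on $\{\ell=0\}$ with $\|g\|_p=1$. As before, $g$ may be supported in a cube of side $R$. Section~\ref{sec:good}, including Lemma~\ref{lem:below}, applies without change to this $\ell$. It remains to prove the bound of Lemma~\ref{lem:above}.

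Let $t=(\ell(x),\ell(\zeta))$ and take $G_R$ from \eqref{eq:green}, so that $G_R\gtrsim\phi_1/R$. If $|w'|\le c_0|w_0|$, then $|w|^2\asymp|\ell(\zeta)|$. Otherwise the Gaussian in \eqref{eq:lift} is at most $e^{-c|w|^2}$. We can therefore apply \eqref{eq:test} for the current of $f$ itself to $G_R$, with the same cutoffs as above and an error $O(1)$. Discarding the nonpositive term that contains $\delta_{CR}$ gives
\[
 \la\phi_1A^b,V\ra\lesssim1+R\int_{|t-t_0|\le1}|V|\,|\chi^b|^2\,dx\,dw.
\]
On this region the same dichotomy gives $|\chi^b|^2\lesssim e^{-c|w|^2}|g|^2*\la\cdot\ra^{-N}$, where the convolution is on the slice. Apply H\"older's inequality and (b), recalling that $d\sigma=|w_0|^{2m-2}dw$. The dual factor contains the weight $|w_0|^{-(2m-2)/m}$, which is locally integrable on $\C$. The integral is thus at most $C(L^m\E/R)^{1/n}$, as required.
\end{proof}

\section{Square functions for elliptic quadrics}\label{sec:quadric}
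\begin{proof}[Proof of Theorem~\ref{thm:quadric}]
Each point of $\Sigma$ has a neighborhood that is an affine image of a neighborhood of the origin in one of the quadrics
\[
 \Sigma_\varepsilon=\bigl\{\kappa(v)(\tfrac12|v|^2,-v)\bigr\},\qquad \kappa(v)=(1+\tfrac12\varepsilon|v|^2)^{-1},\qquad \varepsilon\in\{1,0,-1\}.
\]
These are the ellipsoid, the paraboloid and the hyperboloid. Define $U_\theta$ for $\Sigma_\varepsilon$ as in Section~\ref{sec:reduction}, now with data on $\R^m$ and waves on $\R^n$. The reductions of Section~\ref{sec:reduction} and the selection of good points in Section~\ref{sec:good} are unchanged. It therefore suffices to prove $\E\lesssim LR$ when $\|S\|_{p_n}=1$.

\textbf{The current.} Put $\varpi(T,X,y)=(T-\varepsilon y,X)$. If $f$ is a wave for $\Sigma_\varepsilon$, then $e^{iy}f\circ\varpi$ is a wave for the cone. For its lift in the chart $0$, the products $\Psi_j\overline\Psi_k$ depend on $x$ only through $\varpi x$. By \eqref{eq:div}, $\LL^0$ descends to a symmetric operator $\LL$ on $\R^n\times\C^n_w$. From now on write $x=(T,X)\in\R^n$ and
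\[
 \zeta=(\tau,P)=\varpi Q(w,w)=(w_0^2-\tfrac12\varepsilon\,w'\cdot w',\ w_0w').
\]
On functions of $(x,\zeta)$ we have $\LL=[\varpi\chi^0]:\HH$.

\textbf{The lower bound.} Define $W$ as before, with the bump $\varphi$ centered at $(x,\zeta)=(0,0)$, and take $V$ from Remark~\ref{rem:flat}. Let $V^*$ be the convolution of $V$ in $(x,\zeta)$ with a nonnegative test function equal to one on a large fixed ball. Then $V^*\le0$ is smooth and $\HH V^*\ge0$.

For the constant wave, $[\varpi\chi^0]$ is a positive multiple of $[(0,(2w_0,w'))]$, so its integral over $|w|\le1$ is positive definite. For $x\in\mathcal X$, let $A_x$ be the integral of $[\varpi\chi^0]$ over the set $O_x$ of points with $|w|\le1$ and physical variable within $\frac12$ of $x$. By \eqref{eq:plane}, $A_x\gtrsim|f(x)|^2I$. The definition of $V^*$ and property (a) give
\[
 \int_{O_x}\LL V^*\ge\la\varphi_xA_x,V\ra\gtrsim|f(x)|^{p_n}.
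\]
Thus $\E\lesssim\int\phi_0\,\LL V^*$, with $\phi_0$ as in \eqref{eq:cutoff}.

\textbf{The upper bound.} The lift has Gaussian decay where $|w'|>c_0|w_0|$. So we may use the symmetry of $\LL$, as in \eqref{eq:shell}, to get
\[
 \E\lesssim1+R^{-1}\int_{\mathcal R,\ |w'|\le c_0|w_0|}|V^*||\Psi|^2\,dx\,dw.
\]
On this region $w\mapsto\zeta$ is two-to-one and $d\zeta\asymp R^ndw$. Let $\omega_\theta=v_\theta/(1-\frac12\varepsilon|v_\theta|^2)$, so that $(1,\omega_\theta)$ is normal to $\Sigma_\varepsilon$ at the cap $\theta$. Then $|w'-w_0v_\theta|\asymp R^{-1/2}|P-\tau\omega_\theta|$. The kernel estimate and Cauchy--Schwarz give
\[
 |\Psi|^2\lesssim R^{-m/2}\sum_\theta\int\Bigl(1+\frac{|X-X'-T\omega_\theta|+|P-\tau\omega_\theta|}{R^{1/2}}\Bigr)^{-M}|g_\theta(X')|^2\,dX'.
\]
For $1\le2^j\lesssim R^{1/2}$, consider the ellipsoid
\[
 \frac{T^2+|\tau|^2}{R^2}+\frac{|X-X'-T\omega_\theta|^2+|P-\tau\omega_\theta|^2}{4^jR}\le C.
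\]
It has volume comparable to $2^{3mj}R^{3+3m/2}$. It becomes a ball under a real linear map acting simultaneously on $x$ and $\zeta$, and $V^*$ is subharmonic in the new coordinates. Hence the mean of $|V^*|$ over the ellipsoid is at most $|V^*(0,X',0)|$. Summing in $j$ and using (b), we find
\[
 \E\lesssim1+R\int|V^*(0,X',0)|\,S(X')^2\,dX'\lesssim1+R\,(L^m\E/R)^{1/n}.
\]
This gives $\E\lesssim LR$.
\end{proof}

\section{Necessity of a logarithmic loss}\label{sec:lower}
The example compresses wave packets in $m-1$ directions during a short time interval. In the last direction the wave is focused during that interval, but its square function is not.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $\epsilon=p/2-1\in(0,1/m]$. Let $2\le K\le R^{1/2}$ and $r=R/K$.

\textbf{Packets.} Choose a nonzero smooth bump $a\ge0$ with small support near zero. On $\R\times\R$ put
\[
 \phi(x,t)=r^{1/4}\int e^{i(xv-tv^2/2)}a(r^{1/2}v)\,dv.
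\]
Then $|\phi|^2\gtrsim r^{-1/2}$ for $|x|\le r^{1/2}$ and $|t|\le r$. Let $\mathsf S$ denote the square function for a smooth partition of the $v$-axis at scale $R^{-1/2}$. The packet has $O(K^{1/2})$ pieces. For $|t|\le R$ each has height $O(r^{1/4}R^{-1/2})$ and width $R^{1/2}$, and their centers are spaced by $|t|R^{-1/2}$. Summing their squares gives
\begin{equation}\label{eq:spread}
 (\mathsf S\phi)^2\lesssim\la t/R\ra^C\,\mathsf P_{s(t)}(x),\qquad s(t)=R^{1/2}+|t|r^{-1/2},
\end{equation}
where $\mathsf P_s$ is the Poisson kernel. The same holds for translates and Galilean boosts of $\phi$, with $x$ measured from the moving center.

\textbf{Compression.} Choose an integer $J$ with $2^J\asymp r^{1/2}$, so that $J\asymp L$. Put $\rho=J/(2J+2)$; then $\rho^k\asymp2^{-k}$ for $k\le J$. For $\omega\in\{0,1\}^J$, let $\phi_\omega$ be the packet centered on the line
\[
 x_\omega(t)=\sum_{k=1}^J\omega_kc_k(t),\qquad c_k(t)=\rho^k(t-rk/J).
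\]
The velocities $v_\omega=\sum\omega_k\rho^k$ lie in $[0,1]$ and are $\rho^J$-separated. With independent random signs, put $u=2^{-J/2}\sum_\omega\pm\phi_\omega$.

For $0\le t\le r/2$, let $k_0=\lfloor Jt/r\rfloor$. Then $\sum_{k>k_0}|c_k|\lesssim2^{-k_0}r/J$. So the $r^{1/2}$-neighborhood of the centers has measure $O(r/J)$, and $\mathbb E|u|^2$ has integral at least $c$ over it. By the Jensen and H\"older inequalities,
\begin{equation}\label{eq:big}
 \mathbb E\int|u|^p\,dx\gtrsim(L/r)^\epsilon,\qquad 0\le t\le r/2.
\end{equation}
Put $\mu_t(x)=2^{-J}\sum_\omega\mathsf P_{s(t)}(x-x_\omega(t))$, which has integral one. By \eqref{eq:spread}, the Khintchine inequality and H\"older's inequality,
\[
 \mathbb E\int(\mathsf Su)^p\,dx\lesssim\la t/R\ra^C\Bigl(\int\mu_t^2\,dx\Bigr)^\epsilon.
\]
If $|t|\ge2r$, then $|c_{k+1}|\le|c_k|/2$. The centers are then separated by $|c_J|\asymp|t|r^{-1/2}\lesssim s(t)$, so $\mu_t\lesssim1/|t|$. For $|t|\le2r$ we have $s(t)\asymp R^{1/2}$, and expanding the square gives
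\[
 \int_{|t|\le2r}\int\mu_t^2\,dx\,dt\lesssim4^{-J}\sum_{\omega,\omega'}\frac1{|v_\omega-v_{\omega'}|+r^{-1/2}}\lesssim L.
\]

\textbf{The example.} Take independent copies $u_1,\dots,u_{m-1}$ of $u$. Take a Schwartz function $\psi$ with compact spectrum and $|\psi|\ge1$ on $[0,1]$. Set
\[
 f=\psi(t/R)\,\phi(x_m,t)\prod_{i<m}u_i(x_i,t).
\]
Its spectrum lies within $O(1/R)$ of a bounded patch of the paraboloid. For the product partition, its square function is $S_f=|\psi(t/R)|\,\mathsf S\phi\prod_i\mathsf Su_i$. Put $r_*=r^{1-m\epsilon+\epsilon/2}$. By \eqref{eq:big},
\[
 \mathbb E\int|f|^p\gtrsim r_*L^{(m-1)\epsilon}.
\]
By \eqref{eq:spread}, $\int(\mathsf S\phi)^p\,dx\lesssim\la t/R\ra^Cs(t)^{-\epsilon}$. On $|t|\le2r$ we apply Jensen's inequality in $t$, which is allowed because $(m-1)\epsilon<1$. On $|t|\ge2r$ we use $\mu_t\lesssim1/|t|$ and the decay of $\psi$. The result is
\[
 \mathbb E\int S_f^p\lesssim r_*\Bigl(L^{(m-1)\epsilon}K^{-\epsilon/2}+\int_1^Ks^{-m\epsilon}\,ds\Bigr).
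\]
Choose $K$ by $K^{1-m\epsilon+\epsilon/2}=L^{(m-1)\epsilon}$. Then $K^{\epsilon/2}=L^\gamma$, where
\[
 \gamma=\frac{(m-1)\epsilon^2}{2-(2m-1)\epsilon}
\]
is the exponent in the theorem. For $p<p_n$ the ratio of the two expectations is at least $cL^\gamma$. For $p=p_n$ we have $\gamma=1-1/m$, and the ratio is at least $cL^\gamma/\log L$.

After a fixed affine map and a change of $R$ by a constant factor, each piece of $f$ lies in a canonical cap of $\Sigma$, and each cap receives $O(1)$ pieces. Grouping them increases the square function by at most a constant factor. This proves the bounds for $C_p^\Sigma(R)$.

For the cone, multiply every piece by $e^{iy}\psi(y/R)$, as in the slicing argument of \cite{T}. After a fixed linear change of variables, the new pieces have spectra in canonical sectors, again with bounded multiplicity. Both norms are multiplied by the same factor, so the lower bound also holds for $C_p(R)$.
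\end{proof}

\begin{thebibliography}{99}
\bibitem{A} S. Alesker, \emph{Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables}, Bull. Sci. Math. \textbf{127} (2003), 1--35; arXiv:math/0104209.
\bibitem{B} Z. B\l ocki, \emph{Estimates for the complex Monge--Amp\`ere operator}, Bull. Polish Acad. Sci. Math. \textbf{41} (1993), 151--157.
\bibitem{C} A. C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. \textbf{99} (1977), 1--22.
\bibitem{CDW} A. Cushman, C. Demeter and S. Wu, \emph{Diameter-free reverse inequalities and superorthogonality}, arXiv:2609.13105.
\bibitem{F1} C. Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. \textbf{94} (1971), 330--336.
\bibitem{F2} C. Fefferman, \emph{A note on spherical summation multipliers}, Israel J. Math. \textbf{15} (1973), 44--52.
\bibitem{GWZ} L. Guth, H. Wang and R. Zhang, \emph{A sharp square function estimate for the cone in $\R^3$}, Ann. of Math. \textbf{192} (2020), 551--581.
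\bibitem{K} U. Keich, \emph{On $L^p$ bounds for Kakeya's maximal function and the Minkowski dimension in $\R^2$}, Bull. London Math. Soc. \textbf{31} (1999), 213--221.
\bibitem{MZ} X.-N. Ma and J. Zhu, \emph{The Dirichlet problem for quaternionic Monge--Amp\`ere equations on flat quaternionic quotients}, arXiv:2611.03214.
\bibitem{OAI} OpenAI, manuscript on the Euclidean local smoothing conjecture in all dimensions, October 25, 2026.
\bibitem{S} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.
\bibitem{T4} F. Temur, \emph{The square function estimate for the cone in four dimensions}, arXiv:2610.12681.
\bibitem{T} F. Temur, \emph{The square function estimates for cones in arbitrary dimensions and elliptic quadrics}, arXiv:2611.07085.
\bibitem{W} X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective}, arXiv:2611.30274.
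\bibitem{Z} J. Zhu, \emph{Dirichlet problem of quaternionic Monge--Amp\`ere equations}, J. Differential Equations \textbf{262} (2017), 925--944; arXiv:1403.3197.
\end{thebibliography}
\end{document}
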